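\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\gn}{{\mathfrak n}}
\newcommand{\gq}{{\mathfrak q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\length}{length}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
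\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Cones without Small Cohen--Macaulay Modules\\ in Every Birational Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every complex variety of dimension at least three is birational to a smooth projective variety whose completed cone, in a suitable embedding, has no finitely generated maximal Cohen--Macaulay module. In particular, there are smooth rational threefolds that carry no arithmetically Cohen--Macaulay bundle.
\end{abstract}

\section*{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$, and let $H$ be a very ample divisor on $X$. The \emph{completed cone} over $(X,H)$ is the ring
$$
\widehat R(X,H)=\prod_{t\ge 0}H^0(X,\cO_X(tH)),
$$
a normal local domain of dimension $n+1$ with an isolated singularity. A \emph{small Cohen--Macaulay module} over a local ring is a nonzero finitely generated module whose depth is the dimension of the ring. The graded sources of such modules over $\widehat R(X,H)$ are the \emph{arithmetically Cohen--Macaulay} (ACM) bundles: the nonzero vector bundles $\cE$ on $X$ with $H^i(\cE(tH))=0$ for all $t$ and all $0<i<n$.

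Hochster \cite{Hochster} conjectured that every complete local domain has a small Cohen--Macaulay module. This has recently turned out to be false. Building on his surfaces without Ulrich bundles \cite{An1}, Anghel \cite{An2} proved that $(X,H)$ has no ACM bundle if
\begin{equation}\label{numerical}
(n+1)H^n<\big(K_X^2-2c_2(X)\big)\cdot H^{n-2},
\end{equation}
a condition that Lopez \cite{Lopez} had used to exclude Ulrich bundles. A counterexample to the conjecture itself, of dimension three, was given in \cite{OpenAI}; see \cite{An3} for a survey and an extension to higher dimensions.

The varieties shown to satisfy (\ref{numerical}) in \cite{An2} are certain surfaces of general type, products having such a factor, and complete intersections in these products. It is natural to ask whether the conjecture survives for cones over varieties of simple birational type. To our knowledge it was open even whether every smooth rational projective variety has an ACM bundle. The answer to both questions is negative:

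\begin{theorem}\label{rational}
There is a smooth rational threefold in projective space whose completed cone has no small Cohen--Macaulay module.
\end{theorem}

In fact the birational type plays no role at all, and neither does the inequality (\ref{numerical}).

\begin{theorem}\label{main}
Let $Z$ be a smooth complex projective variety of dimension $n\ge 3$. There are a smooth projective variety $X$, a birational morphism $X\to Z$, and a very ample divisor $H$ on $X$, such that $\widehat R(X,H)$ has no small Cohen--Macaulay module. In particular $(X,H)$ has no ACM bundle of any rank. The pair $(X,H)$ may be chosen so that \textup{(\ref{numerical})} does not hold.
\end{theorem}

These rings have dimension at least four. The construction also gives examples of dimension three, the smallest possible, with any prescribed fraction field.

\begin{corollary}\label{dimension three}
Every complex threefold is birational to a normal projective threefold with an isolated singular point whose completed local ring has no small Cohen--Macaulay module.
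\end{corollary}

We do not know whether $X$ itself can be a Fano variety, or can have trivial canonical bundle.

Our obstruction is carried by a single divisor of $X$. The mechanism can already be seen in a case where ACM bundles are plentiful.

\begin{example}\label{blowup}
Let $X$ be the blowup of a point of $\PP^3$, with exceptional plane $D$ and hyperplane class $L$, and let $H=2L-D$. If $\cE$ is ACM, then
$$
H^1(\cE(tH)|_D)\subset H^2(\cE(tH-D)).
$$
Multiplication by a section of $H+D=2L$ maps the right-hand side to $H^2(\cE((t+1)H))=0$. Thus the product of a section of $H+D$ and a section of $H-D=2(L-D)$ acts as zero. These products restrict to all the quadrics on $D$, so the quadrics annihilate $\bigoplus_tH^1(\cE|_D(t))$, whatever the rank of $\cE$.
\end{example}

We write $\tau(S)=K_S^2-8\chi(\cO_S)=(c_1^2-2c_2)/3$ for the signature of a smooth projective surface $S$.

\begin{proof}[Outline of the proof of Theorem \ref{main}]
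Suppose for simplicity that $n=3$. We replace the plane in Example \ref{blowup} by a surface $S$ whose signature is much larger than its degree. The Signature Theorem, stated in \S\ref{obstruction section}, says that on the punctured cone over such a surface the first cohomology of a vector bundle is never killed by a small power of the maximal ideal. The argument of the example makes no use of the grading, and so it excludes all small Cohen--Macaulay modules.

The main difficulty is to find such a surface, with conormal bundle $\cO_S(1)$, on a smooth model of $Z$. In \S\ref{pencils} we produce one that moves in a pencil on $Z$. It comes from a cover of the quintic del Pezzo surface, as in Hirzebruch \cite{Hirzebruch}. We need the Galois group to be cyclic in order to get a pencil, and we need the inertia groups to be small in order to get an embedding of small degree. We arrange both by extracting roots of fifteen cross-ratios, of fifteen different prime orders. In \S\ref{main proof} we modify one member of the pencil so that it can be contracted, after which the other members can be resolved at no cost. The Signature Theorem is proved in \S\ref{signature section}.
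\end{proof}

\section{An Obstruction Carried by a Divisor}\label{obstruction section}

Set $T=\CC[[x,y,z]]$, with maximal ideal $\gn$, and let $B\to\Spec T$ be the blowup of $\gn$, with exceptional divisor $E=\PP^2$. Let $S$ be a smooth connected projective surface with an ample divisor $A$. By a \emph{neighborhood} of $(S,A)$ we mean a connected regular scheme $W$ with a finite surjective map $\pi\colon W\to B$ such that $\pi^{-1}(E)=S$ as schemes and $\pi^*\cO_E(1)=\cO_S(A)$. The map $\pi$ is then flat of degree $A^2$, and $\cO_W(-S)|_S=\cO_S(A)$.

For example, three sections of $A$ without common zeros define a map from the total space of $\cO_S(-A)$ to $\Aff^3$. Base change to $\Spec T$ gives a neighborhood of $(S,A)$.

\begin{theorem}[Signature]\label{signature}
For each integer $c\ge1$ there is a constant $\kappa(c)$ with the following property. If $W$ is a neighborhood of $(S,A)$, and there is a nonzero vector bundle $\cV$ on $W\setminus S$ such that $\gn^cH^1(W\setminus S,\cV)=0$, then
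$$
\tau(S)\le\kappa(c)\,A^2.
$$
\end{theorem}

This is a quantitative form of the comparison of signature and degree that underlies the known counterexamples. For bundles coming from $S$, the closest earlier statement is the lower bound for $\sum_th^1(\cE(tA))$ of Anghel and Chindea \cite[Theorem G]{AC}. We postpone the proof to \S\ref{signature section}, and explain here how the theorem is applied.

\begin{proposition}\label{obstruction}
For each $n\ge3$ there is a constant $\kappa_n$ with the following property. Let $X$ be a smooth projective variety of dimension $n$, with $H$ very ample. Let $S\subset\PP^r$ be a smooth surface, not necessarily connected, and write $s_i$ and $u_j$ for the coordinates on $\PP^r$ and $\PP^{n-3}$. Suppose that
\begin{enumerate}
\item $X$ contains a divisor $D\cong S\times\PP^{n-3}$ with $\cO_D(H)=\cO(1,1)$;
\item there are sections $q_{ij}\in H^0(\cO_X(H))$ that restrict to $s_iu_j$ on $D$, and the product of any two of them is also the product of a section of $H+D$ and a section of $H-D$.
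\end{enumerate}
If $\widehat R(X,H)$ has a small Cohen--Macaulay module, then $\tau(S)\le\kappa_n\deg S$.
\end{proposition}

\begin{proof}
Let $U$ be the punctured spectrum of $\widehat R=\widehat R(X,H)$. It is regular and connected, it is flat over $X$, and the pullback of $\cO_X(H)$ to $U$ is trivial. We pull back line bundles and subvarieties from $X$ to $U$ without changing their names. A small Cohen--Macaulay module restricts to a nonzero vector bundle $\cM$ on $U$ with
$$
H^i(U,\cM)=0\qquad\hbox{for }0<i<n.
$$
Let $\gq\subset\widehat R$ be the ideal generated by the $q_{ij}$. By condition 2, multiplication by a product of two generators of $\gq$ factors as
$$
\cM(-D)\longrightarrow\cM(H)\longrightarrow\cM(2H-D)\cong\cM(-D),
$$
and the middle term is isomorphic to $\cM$. Hence $\gq^2$ kills $H^i(\cM(-D))$ for $0<i<n$. It therefore kills $H^i(\cM|_D)\subset H^{i+1}(\cM(-D))$ for $0<i<\dim D$.

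Next choose a flag of linear subspaces of $\PP^{n-3}$ and put $D_k=S\times\PP^k$. Suppose that $k>0$ and that $\gq^c$ kills $H^i(\cM|_{D_k})$ for $0<i<\dim D_k$. Multiplication by any product $s_lu_j$ on $\cM|_{D_k}(0,-1)$ factors through $\cM|_{D_k}$, so $\gq^{c+1}$ kills $H^i(\cM|_{D_k}(0,-1))$ in the same range. From the sequence
$$
0\to\cM|_{D_k}(0,-1)\to\cM|_{D_k}\to\cM|_{D_{k-1}}\to0
$$
we see that $\gq^{2c+1}$ kills $H^i(\cM|_{D_{k-1}})$ for $0<i<\dim D_{k-1}$. By induction, $\gq^c$ kills $H^1(\cM|_{D_0})$ for some $c$ depending only on $n$.

Let $S'$ be a connected component of $D_0=S$, and choose linear combinations $x,y,z$ of the $q_{ij}$ with no common zero on $S'$. The quotient of the section ring of $(X,H)$ by the ideal of $S'$ is finite over $\CC[x,y,z]$, so its completion is obtained by tensoring with $T$. Thus the preimage of $S'$ in $U$ is $W\setminus S'$, where $W$ is the neighborhood defined by $x,y,z$. Theorem \ref{signature} gives $\tau(S')\le\kappa(c)\deg S'$. Now add over the components.
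\end{proof}

\section{Pencils of Positive Signature}\label{pencils}

The surfaces to which we will apply Proposition \ref{obstruction} are supplied by the next two statements.

\begin{proposition}\label{pencil}
For every $C>0$ there are a smooth projective family $\cS\to\CC^*$ of connected surfaces, a relatively very ample divisor $A$ on $\cS$, and a birational morphism $\phi\colon\cS\to(\PP^1)^3$, such that on each fiber $S$ we have
$$
\tau(S)>C\,(A^2+A\cdot F_3).
$$
Here $F_i$ is the pullback of the class of a point from the $i$-th factor $\PP^1$.
\end{proposition}

\begin{corollary}\label{fibration}
Let $Z$ be a smooth projective variety of dimension $n\ge3$, and let $C>0$. There are an open neighborhood $V$ of $0\in\Aff^{n-2}$, an irreducible closed subvariety $\cZ\subset\PP^r\times V$ that is smooth over $V$, and a birational morphism $\cZ\to Z$, such that the fiber $\cZ_0$ is a surface with $\tau(\cZ_0)>C\deg\cZ_0$.
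\end{corollary}

\begin{proof}[Proof of Corollary \ref{fibration}]
After blowing up $Z$ we may assume that there is a surjective morphism
$$
(\psi,\psi')\colon Z\to(\PP^1)^3\times(\PP^1)^{n-3}.
$$
Fix a very ample divisor $H_Z$. A general fiber $Z'$ of $\psi'$ is smooth of dimension three. Let $h_1,h_2,h_3$ be the classes on $Z'$ pulled back from the three factors by $\psi$, and put $d=h_1h_2h_3>0$ and $d'=H_Zh_1h_2$. These numbers are fixed before we choose $\cS$.

Let $\psi_k$ be $\psi$ followed by $(x,y,z)\mapsto(x^k,y^k,z)$ and then by a general element of $PGL_2^3$. Let $\cZ$ be the fiber product of $\phi$ and $\psi_k$. By Kleiman's theorem on general translates \cite{Kleiman}, $\cZ$ is smooth of pure dimension $n$, and the preimage of a given proper closed subset of $\cS$ has smaller dimension. Since $\phi$ is birational, it follows that $\cZ$ is irreducible and birational to $Z$. The map $\cZ\to\CC^*\times(\PP^1)^{n-3}$ is projective, and $A+H_Z$ is relatively very ample.

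A general fiber $S'\subset S\times Z'$ of this map is the preimage of the diagonal of $(\PP^1)^3$. The class of the diagonal pulls back to
$$
(F_1+kh_1)(F_2+kh_2)(F_3+h_3)=k^2h_1h_2(F_3+h_3)+O(k),
$$
which is nonzero. So $S'$ is nonempty, and by generic smoothness it is a smooth surface of this class. Its normal bundle is pulled back from the tangent bundle of $(\PP^1)^3$, on which the additive class $p_1=c_1^2-2c_2$ vanishes. Thus $3\tau(S')=(p_1(S)+p_1(Z'))\cdot[S']$, and we get
\begin{align*}
\tau(S')&=k^2d\,\tau(S)+O(k),\\
(A+H_Z)^2\cdot[S']&=k^2\big(d\,A^2+2d'\,A\cdot F_3\big)+O(k).
\end{align*}
By Proposition \ref{pencil} we can choose $\cS$, and then $k$, so that the ratio exceeds $C$. It remains to restrict to a small affine neighborhood of a general point of the base, and to take that point as the origin.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pencil}]
Let $Y=\overline M_{0,5}$ be the quintic del Pezzo surface. Its boundary $\partial$ is the sum of ten $(-1)$-curves $D_{ij}$, indexed by the two-element subsets of $\{1,\dots,5\}$, and two of them meet exactly when their subsets are disjoint. We call the fifteen points of intersection the \emph{corners}. With $Y^\circ=Y\setminus\partial$, we have
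$$
\partial\sim-2K_Y,\qquad\partial^2=20,\qquad(K_Y+\partial)^2=5,\qquad e(Y^\circ)=2,
$$
where $e$ is the topological Euler characteristic. Taking divisors identifies the units of $Y^\circ$, modulo constants, with
$$
M=\Big\{\nu\in\ZZ^{10}\ \Big|\ \sum_{j\ne i}\nu_{ij}=0\hbox{ for all }i\Big\}\cong\ZZ^5.
$$
Let $\TT$ be the torus with character group $M$. Let $\Sigma$ be the fan whose rays are spanned by the ten functionals $\nu_{ij}$, with one two-dimensional cone for each corner. We will use the fact that $Y$ is a closed subvariety of the toric variety $X(\Sigma)$, and that the multiplication map $\TT\times Y\to X(\Sigma)$ is smooth and surjective (Tevelev \cite[Theorems 1.4, 1.5 and 5.5]{Tevelev}). For the toric geometry below, see \cite{CLS}.

Throughout, $N$ is a large integer, all implied constants are absolute, and $|\cdot|$ is the sum of the absolute values of the coordinates. We call a lattice \emph{fine} if every point of its real span is within $O(1/N)$ of the lattice. A fine lattice is generated by its vectors of length $O(1/N)$, as one sees by approximating closely spaced points along a segment.

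\medskip\noindent\emph{Step 1: The lattice.}
Each of the five conic fibrations of $Y$ has three singular fibers, such as $D_{12}+D_{34}$, $D_{13}+D_{24}$ and $D_{14}+D_{23}$. Their differences, taken up to sign, are fifteen primitive vectors $\xi_1,\dots,\xi_{15}$ of $M$, the cross-ratios. Any fourteen of them span $M_\RR$. Choose distinct primes $p_1,\dots,p_{15}$ between $N$ and $2N$, and set
$$
M'=M+\sum_l\ZZ\,\xi_l/p_l.
$$
This lattice is fine, and $M'/M$ is cyclic of order $q=\prod p_l$.

By symmetry it is enough to describe what we do at the corner $\sigma=D_{12}\cap D_{34}$. Write $\nu_\sigma=(\nu_{12},\nu_{34})$. Under $\nu\mapsto\nu_\sigma$, four of the $\xi_l$ go to $\pm(1,0)$, four go to $\pm(0,1)$, and two go to $\pm(1,1)$. The remaining five span the three-dimensional kernel $\sigma^\perp$. Hence $M'\cap\sigma^\perp$ is fine, and the image of $M'$ is
$$
\Lambda=\ZZ\,(1/a,0)+\ZZ\,(0,1/b)+\ZZ\,(1/c,1/c),
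$$
where $a,b\asymp N^4$ and $c\asymp N^2$ are pairwise coprime. The lattice $\Lambda$ has covolume $v=1/abc\asymp N^{-10}$, and $M\cap\sigma^\perp$ has index $qv$ in $M'\cap\sigma^\perp$. The first two generators of $\Lambda$ are primitive and span a sublattice of index $c$. In particular, nonzero vectors of $\Lambda$ have length at least $\lambda=1/(c\max(a,b))\asymp N^{-6}$.

\medskip\noindent\emph{Step 2: The surface.}
Let $Q\subset\RR^2$ be the closed quadrant spanned by $(1,0)$ and $(0,-1)$. List the Hilbert basis of $\Lambda\cap Q$ in order of slope:
$$
w_0=(1/a,0),\ w_1,\ \dots,\ w_s,\ w_{s+1}=(0,-1/b).
$$
Adjacent vectors form a basis of $\Lambda$. The vectors $w_1,\dots,w_s$ lie in the open rectangle spanned by $w_0$ and $w_{s+1}$, so $1\le s<c$.

Given $z\in M'$, we enlarge this list as follows: as long as $z_\sigma$ or $-z_\sigma$ lies in the interior of the cone spanned by two adjacent vectors, we insert their sum between them. Length is additive on $Q$, so the lengths of the inserted vectors increase by at least $\lambda$ at each step and never exceed $|z|$. Put $\delta=N^{-1/4}$. By Lemma \ref{counting} below, we can choose $z$ so that
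\begin{equation}\label{choice}
\begin{gathered}
z\hbox{ generates }M'/M,\qquad|z|\le N^{-1/2},\qquad\hbox{and}\\
\hbox{at each corner the inserted vectors have total length }O(\delta).
\end{gathered}
\end{equation}

Subdivide each two-dimensional cone of $\Sigma$ by the rays orthogonal to the vectors of its enlarged list. We get a fan $\Sigma'$ that is regular for the lattice dual to $M'$, and $z$ does not change sign on any of its cones. Thus the character $\chi^z$ of the torus $\TT'$ of $M'$ defines a morphism $X(\Sigma')\to\PP^1$. Set
$$
S=Y\times_{X(\Sigma)}X(\Sigma'),\qquad g\colon S\to Y.
$$
The multiplication map $\TT'\times S\to X(\Sigma')$ is a base change of the smooth map $\TT'\times Y\to X(\Sigma)$. So $S$ is a smooth complete surface, transverse to the orbits. Its boundary $\Delta$ has simple normal crossings, and $K_S+\Delta=g^*(K_Y+\partial)$. Over $Y^\circ$, the map $g$ is obtained by extracting a $q$-th root of the unit $qz\in M$. This unit is not divisible in $M$ by any $p_l$, so $S$ is connected.

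\medskip\noindent\emph{Step 3: The signature.}
First consider the surface $S_0$, with boundary $\Delta_0$, obtained in the same way without inserting any vectors. The residue sequence gives
$$
3\tau(S_0)=(K_{S_0}+\Delta_0)^2-2e(S_0\setminus\Delta_0)+\sum_\Gamma\Gamma^2=5q-4q+\sum_\Gamma\Gamma^2,
$$
where $\Gamma$ runs over the components of $\Delta_0$. Over the corner $\sigma$ there are $qv$ chains of $s$ rational curves, and the $i$-th curve in a chain has self-intersection $-|\det(w_{i-1},w_{i+1})|/v\ge-c$. These curves contribute $O(qvc^2)=O(qN^{-6})$ to the sum.

Let $\widetilde D$ be the union of the components that dominate $D_{12}$; they are disjoint. The pullback of $D_{12}$ has multiplicity $\beta/v$ along the curves corresponding to a vector $(\alpha,-\beta)$. This is $ac$ along $\widetilde D$ and is smaller along the chains. Intersecting the pullback with $\widetilde D$, and using $D_{12}^2=-1$, we find that $0\le-\widetilde D^2\le q/(ac)^2+n_{12}$, where $n_{12}=O(qN^{-10})$ is the number of chains that meet $\widetilde D$.

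Finally, $S$ is obtained from $S_0$ by blowing up $qv$ points for each vector inserted at $\sigma$, and likewise at the other corners. There are at most $|z|/\lambda=O(N^{11/2})$ such vectors at each corner. Altogether,
\begin{equation}\label{tau}
\tau(S)=q/3+o(q).
\end{equation}

\medskip\noindent\emph{Step 4: The embedding.}
Put $\epsilon=N^{-1/8}$, and for each pair $ij$ choose $\epsilon_{ij}\in\nu_{ij}(M')$ within $\delta$ of $\epsilon$. Start at a point of $\Lambda$ with first coordinate $-\epsilon_{12}$. Add successively the vectors of the enlarged list other than $w_0$ and $w_{s+1}$, from the steepest to the flattest, using $w_1$ exactly $k$ times and each of the others once. Since $w_0,w_1$ is a basis, the second coordinate of $w_1$ is $-1/bc$. We can therefore choose $1\le k\le c$, and translate the starting point by a multiple of $(0,1/b)$, so that the path ends at a point with second coordinate $-\epsilon_{34}$.

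Let $P_\sigma$ be the sum of this path and $\RR_{\ge0}^2$. It is a convex polygonal region with vertices in $\Lambda$, and its normal fan is our subdivision of the cone of $\sigma$. The path has length $O(\delta)$ by (\ref{choice}), so all the vertices are within $O(\delta)$ of $(-\epsilon,-\epsilon)$. Define
$$
P=\{\nu\in M_\RR\mid\nu_\sigma\in P_\sigma\hbox{ for every corner }\sigma\}.
$$
It is defined by one inequality for each ray of $\Sigma'$. All coordinates are at least $-2\epsilon$ on $P$, and their sum is zero, so $P$ is bounded.

Let $\mu\in M_\RR$ have coordinates $-1$ at $12$ and $34$, coordinates $1/2$ at $13$, $14$, $23$ and $24$, and $0$ elsewhere. Suppose that $\nu$ is within $O(\delta)$ of $\epsilon\mu$ and that $\nu_\sigma\in P_\sigma$. At any other corner, both coordinates of $\nu$ satisfy $\nu_{ij}\ge-\epsilon_{ij}$ and at least one of them exceeds $-\epsilon/2$. Hence $\nu\in P$, and the inequalities of all the rays outside the cone of $\sigma$ are strict at $\nu$.

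Now let $\gamma$ be a maximal cone of $\Sigma'$, corresponding to a vertex of $P_\sigma$. Since $M'\cap\sigma^\perp$ is fine, this vertex lifts to a point $m\in M'$ within $O(\delta)$ of $\epsilon\mu$. By the last paragraph $m\in P$, with equality only for the two rays of $\gamma$. For the same reason $m+m'\in P$ whenever $m'$ is a vector of length $O(1/N)$ in $M'\cap\sigma^\perp$, or a lift of length $O(\delta)$ of one of the two primitive edge vectors at the vertex. These vectors $m'$ generate the monoid $\gamma^\vee\cap M'$.

It follows that the characters in $P\cap M'$ define a morphism from $X(\Sigma')$ to projective space, that the preimage of the affine chart belonging to $m$ is $\Spec\CC[\gamma^\vee\cap M']$, and that the morphism is a closed embedding over this chart. In particular it embeds $S$. Let $A$ be the restriction to $S$ of the corresponding torus-invariant divisor.

The bounds $\nu_{ij}\ge-2\epsilon$ on $P$ show that $2\epsilon g^*\partial-A$ is effective. Likewise $2\epsilon g^*\partial-F_3$ is effective, where $F_3$ is the polar divisor of $\chi^z$. Since $A$, $F_3$ and $g^*\partial$ are nef,
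\begin{equation}\label{degree}
A^2+A\cdot F_3\le2\,(2\epsilon)^2(g^*\partial)^2=160\,\epsilon^2q=o(q).
\end{equation}

\medskip\noindent\emph{Step 5: The pencil.}
The group $G=\ker(\TT'\to\TT)$ acts on $S$ and on $\cO_S(A)$, and $\chi^z$ identifies it with the group of $q$-th roots of unity. Let $G$ act on $\CC^*$ through $\chi^{-z}$, and set $\cS=(S\times\CC^*)/G$. The action is free. Hence $\cS\to\CC^*/G\cong\CC^*$ is smooth with all fibers isomorphic to $S$, and $A$ descends to a relatively very ample divisor.

The map $(s,t)\mapsto(g(s),t\chi^z(s))$ induces a morphism $\cS\to Y\times\PP^1$ that is an isomorphism over $Y^\circ\times\CC^*$. Two of the conic fibrations give a birational morphism $Y\to\PP^1\times\PP^1$, and we take $\phi$ to be the composite. For large $N$ the required inequality follows from (\ref{tau}) and (\ref{degree}).
\end{proof}

It remains to justify the choice of $z$. What is needed is that most lattice vectors have no large partial quotients. Estimates in a similar spirit were used by Urz\'ua \cite{Urzua} to control the Chern numbers of cyclic covers.

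\begin{lemma}\label{counting}
For large $N$ there is a vector $z\in M'$ satisfying \textup{(\ref{choice})}.
\end{lemma}

\begin{proof}
Put $\rho=N^{-1/2}$. Since $M'$ is fine, it has $\asymp q\rho^5$ vectors of length at most $\rho$. We show that all but $o(q\rho^5)$ of them will do. A vector that does not generate $M'/M$ lies in one of the fifteen sublattices obtained by omitting a generator $\xi_l/p_l$. These sublattices are fine and have index at least $N$, so they account for $O(q\rho^5/N)$ vectors.

Fix a corner $\sigma$ and put $\eta=N^{-7/2}$. Call $y\in\Lambda\cap Q$ \emph{bad} if $y=\alpha m+\beta w$, with integers $\alpha,\beta\ge1$, for some basis $m,w\in Q$ of $\Lambda$ such that
$$
|m|\ge\max(\eta,|w|/\delta).
$$
Suppose that $|z|\le\rho$ and that neither $z_\sigma$ nor $-z_\sigma$ is bad. Since $\Lambda$ has a fundamental domain of diameter $O(N^{-4})$, it has $O(\eta^2/v)$ vectors of length less than $\eta$, and their total length is $O(\eta^3/v)=O(N^{-1/2})$. If $m$ is an inserted vector with $|m|\ge\eta$ and $m+w$ is the next one, then $|w|>\delta|m|$. So the lengths of these longer inserted vectors grow by a factor of at least $1+\delta$ at each step, and their sum is $O(\rho/\delta)=O(\delta)$, as required.

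We now count the bad vectors of length at most $\rho$. For fixed $w$, the vectors $m$ allowed in the definition form at most two progressions $m_0+kw$, $k\ge0$. A combination of $m_0+kw$ and $w$ with positive integer coefficients is also such a combination of $m_0$ and $w$. So $w$ accounts for at most
$$
\frac{2\rho^2}{|w|\max(\eta,|w|/\delta)}
$$
bad vectors. There are at most $1+t^2/v$ primitive vectors of length at most $t$ in $Q$, because consecutive ones span nonoverlapping triangles of area at least $v/2$. Summing over the dyadic ranges of $|w|$ between $\lambda$ and $\rho$, we find that the number of bad vectors is
$$
O\Big(\frac{\rho^2}{\lambda\eta}+\frac{\rho^2\delta\log N}{v}\Big)=\frac{\rho^2}{v}\,O\big(N^{-1/2}+N^{-1/4}\log N\big)=o(\rho^2/v).
$$
Since $M'\cap\sigma^\perp$ is fine and has covolume $\asymp1/qv$, each vector of $\Lambda$ is the image of $O(qv\rho^3)$ vectors of $M'$ of length at most $\rho$. Thus each corner excludes $o(q\rho^5)$ vectors $z$.
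\end{proof}

\section{Proof of the main result}\label{main proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\cZ\subset\PP^r\times V$ as in Corollary \ref{fibration}, with $C=\kappa_n$, and put $S=\cZ_0$. Choose the coordinates on $\PP^r$ so that $s_0$ does not vanish identically on any component of $S$.

Let $\PP$ be the projective closure of the affine space $\CC^{r+1}\otimes\CC^{n-2}$, and let $\widetilde\PP\to\PP$ be the blowup of the origin $o$, with exceptional divisor $E_o$. The strict transform $\cL$ of the affine cone of tensors $s\otimes u$ is the total space of $\cO(-1,-1)$ on $\PP^r\times\PP^{n-3}$. Consider the morphism
$$
\theta\colon\cL\to\PP^r\times\Aff^{n-2},\qquad s\otimes u\mapsto([s],s_0u).
$$
It restricts to an open embedding on $\cL^\circ=\cL\setminus(E_o\cup\{s_0=0\})$. Let $X_1\subset\widetilde\PP$ be the closure of $\theta^{-1}(\cZ)\cap\cL^\circ$. This is a projective variety birational to $Z$.

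The scheme $\theta^{-1}(\cZ)$ is locally defined in $\cL$ by $r-2$ equations, so its components have dimension at least $n$. Its scheme-theoretic intersection with $E_o$ is
$$
D=S\times\PP^{n-3},
$$
which is smooth of dimension $n-1$. Hence $\theta^{-1}(\cZ)$ is smooth of dimension $n$ along $D$. By the choice of $s_0$, each of its components that meets $D$ also meets $\cL^\circ$. Thus $X_1$ agrees with $\theta^{-1}(\cZ)$ near $E_o$. In particular $X_1\cap E_o=D$, and in a neighborhood of $D$ the variety $X_1$ is smooth and its map to $Z$ is a morphism.

By Hironaka's theorem there is a closed subscheme $\Xi\subset X_1$, disjoint from $D$, whose blowup $X$ is smooth and has a birational morphism to $Z$. Let $E_\Xi$ be the exceptional divisor, and let $L$ be the pullback to $X$ of the hyperplane class of $\PP$. We may regard $\Xi$ as a closed subscheme of $\PP$ not containing $o$. For large $k$ its ideal sheaf is generated by forms of degree $k$. These forms generate $\cO_X(kL-E_\Xi)$ and embed $X$ in the product of $X_1$ and a projective space. Since $2L-E_o$ is very ample on $\widetilde\PP$, the divisor
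$$
H=(kL-E_\Xi)+(2L-D)
$$
is very ample on $X$, and $\cO_D(H)=\cO_D(-D)=\cO(1,1)$.

Let $f$ be a form of degree $k$ that vanishes on $\Xi$ but not at $o$, and let $t$ be a linear form that does not vanish at $o$. We view $f$ as a section of $kL-E_\Xi$, and the coordinates $y_{ij}$ of $\CC^{r+1}\otimes\CC^{n-2}$ as sections of $L-D$. The sections $q_{ij}=f\,t\,y_{ij}$ of $H$ restrict to $s_iu_j$ on $D$, up to a common scalar, and
$$
q_{ij}\,q_{i'j'}=(f\,t^2)\cdot(f\,y_{ij}\,y_{i'j'})
$$
is the product of a section of $H+D$ and a section of $H-D$. Since $\tau(S)>\kappa_n\deg S$, Proposition \ref{obstruction} shows that $\widehat R(X,H)$ has no small Cohen--Macaulay module. If $\cE$ were an ACM bundle, then the completion of $\bigoplus_jH^0(\cE(jH))$ would be such a module.

Finally, $L^n>0$. As $k$ grows, the left side of (\ref{numerical}) therefore grows like $k^n$, while the right side is $O(k^{n-2})$.
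\end{proof}

Theorem \ref{rational} is the case $Z=\PP^3$.

\begin{proof}[Proof of Corollary \ref{dimension three}]
Carry out the construction above with $n=3$ and $C=\kappa(1)$, and choose a component $S'$ of $D=S$ with $\tau(S')>\kappa(1)\deg S'$. Let $X\to X_0\to\PP$ be the Stein factorization. Then $X_0$ is normal, the map $X\to X_0$ contracts $S'$ to a point $p$, and it is an isomorphism over a punctured neighborhood of $p$.

Set $W=X\times_{X_0}\Spec\widehat\cO_{X_0,p}$, a connected regular scheme. Three general linear combinations $x,y,z$ of the $y_{ij}$, viewed as functions, generate the ideal sheaf of $S'$ in $W$. They form a system of parameters of $\widehat\cO_{X_0,p}$, and they define a proper map $W\to B$ that is finite on $S'$, hence finite. Thus $W$ is a neighborhood of $(S',\cO(1))$. A small Cohen--Macaulay module would give a nonzero vector bundle on $W\setminus S'$ with $H^1=0$, contradicting Theorem \ref{signature}.
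\end{proof}

\section{Proof of the Signature Theorem}\label{signature section}

An \emph{extension} of a vector bundle on $W\setminus S$ is a coherent sheaf on $W$ that restricts to the given bundle and has no nonzero local sections supported in $S$. We use the same word for $B$ and $E$. We will choose an extension of $\cV$ by elementary modifications, in the manner of Langton \cite{Langton} and Chen--Sun \cite{ChenSun}, and estimate the Euler characteristic of its restriction to $S$ in two ways.

The upper estimate is the one used in \cite{An2}. For a torsion-free sheaf $F$ of rank $r>0$ on $S$, put
$$
\mu(F)=\frac{(c_1(F)/r-K_S/2)\cdot A}{A^2}.
$$
By Riemann--Roch, $\chi(F(tA))-rA^2(t+\mu(F))^2/2$ is independent of $t$. If $F$ is slope semistable, then Bogomolov's inequality $2rc_2\ge(r-1)c_1^2$ (see \cite[Theorem 3.4.1]{HL}) and the Hodge index theorem give
\begin{equation}\label{bogomolov}
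\frac{\chi(F)}r\le\frac12\Big(\frac{c_1(F)}r-\frac{K_S}2\Big)^2-\frac{\tau(S)}8\le\frac{A^2\mu(F)^2}2-\frac{\tau(S)}8.
\end{equation}
The lower estimate involves only the regular ring $T$.

\begin{proposition}\label{lower bound}
For each $c\ge1$ there is a constant $\kappa'(c)$ with the following property. If $\cV$ is a vector bundle on $B\setminus E$ with $\gn^cH^1(\cV)=0$, then every extension $\cG$ of $\cV$ satisfies
$$
\chi(\cG|_E)\ge-\kappa'(c)\rank\cV.
$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{signature}]
Let $r$ be the rank of $\cV$. Consider the extensions $\cF$ of $\cV$ for which $F=\cF|_S$ is torsion-free; any reflexive extension is one of them. The sheaf $\pi_*\cF$ is an extension of the bundle $\pi_*\cV$, which has rank $rA^2$ and the same cohomology as $\cV$. So Proposition \ref{lower bound} gives
\begin{equation}\label{below}
\chi(F)\ge-\kappa'(c)\,rA^2.
\end{equation}
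In particular we can choose $\cF$ so that $\chi(F)$ is minimal.

Let $0\to F'\to F\to F''\to0$ be an exact sequence of torsion-free sheaves, and let $\cF'$ be the kernel of $\cF\to F''$. There is an exact sequence
$$
0\to F''(A)\to\cF'|_S\to F'\to0,
$$
so both $\cF'$ and $\cF'(S)$ are among the extensions considered. Minimality gives $\chi(F''(A))\ge\chi(F'')$ and $\chi(F'(-A))\ge\chi(F')$. When the sheaves are nonzero, these inequalities say that $\mu(F'')\ge-1/2$ and $\mu(F')\le1/2$.

Thus every Harder--Narasimhan factor of $F$ has $|\mu|\le1/2$. Applying (\ref{bogomolov}) to each factor and adding, we get $\chi(F)\le r(A^2-\tau(S))/8$. Together with (\ref{below}), this proves the theorem with $\kappa(c)=1+8\kappa'(c)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower bound}]
We begin with Horrocks' description of $\cV$ as a syzygy bundle \cite{Horrocks}. The $T$-module $H^0(\cV)$ is reflexive, and its dual has projective dimension at most one. Dualizing a minimal resolution of the dual, we obtain an exact sequence
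$$
0\to H^0(\cV)\to T^{\beta_1}\to T^{\beta_0}\to J\to0,
$$
where the middle map has entries in $\gn$ and $J$ has finite length. It follows that $J\cong H^2_\gn(H^0(\cV))=H^1(\cV)$, so $\length J\le\beta_0\binom{c+2}3$.

Choose $k\ge c$, depending only on $c$, with $\binom{k+2}2>\binom{c+2}3$. The sequence
$$
(T/\gn^k)^{\beta_1}\to(T/\gn^{k+1})^{\beta_0}\to J\to0
$$
is exact, and comparing lengths gives
$$
(\beta_1-\beta_0)\binom{k+2}3\ge\beta_0\binom{k+2}2-\length J\ge\beta_0.
$$
Since $\beta_1-\beta_0=\rank\cV$, we conclude that
\begin{equation}\label{length}
\length J\le\binom{c+2}3\binom{k+2}3\rank\cV.
\end{equation}

Next we build one extension that we can control. Let $\Phi_\bullet$ be the minimal graded free resolution of $\operatorname{gr}_\gn J$ over $\CC[x,y,z]$. This module is generated in degree $0$ and vanishes in degrees $\ge c$. So $\Phi_1$ is generated in degrees $d_i\ge1$, and computing Tor with the Koszul complex shows that $\Phi_2$ has rank at most $3\length J$ and is generated in degrees at most $c+1$. Lift the generators of $\Phi_1$ to elements of $\ker(T^{\beta_0}\to J)$ having them as initial forms. These elements generate the kernel, and they define a surjection
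$$
\bigoplus_i\cO_B(d_iE)\to\cO_B^{\beta_0}
$$
whose restriction to $E$ is the sheafification of $\Phi_1\to\Phi_0$. Let $\cG'$ be its kernel, a vector bundle, and put $G'=\cG'|_E$. Then $G'$ is a subbundle of $\widetilde\Phi_1$ and a quotient of $\widetilde\Phi_2$, and $h^1(G')=\beta_0$. Therefore, for any line $\ell\subset E$,
\begin{equation}\label{model}
\begin{gathered}
\chi(G')\ge-\length J,\qquad\sum_{j\le0}h^0(G'(j)|_\ell)=0,\\
\sum_{j\ge1}h^1(G'(j)|_\ell)\le3\binom c2\length J.
\end{gathered}
\end{equation}

By Schanuel's lemma, $\cG$ and $\cG'$ become isomorphic on $B\setminus E$ after adding copies of $\cO_B(E)$ to each. Since $\cO_B(E)|_E=\cO_E(-1)$, this changes neither $\chi(\cG|_E)$ nor the estimates (\ref{model}). Lemma \ref{comparison} now gives
$$
\chi(\cG|_E)\ge-\Big(1+3\binom c2\Big)\length J,
$$
and (\ref{length}) completes the proof.
\end{proof}

\begin{lemma}\label{comparison}
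Let $\cG$ and $\cG'$ be extensions of the same vector bundle on $B\setminus E$, and put $G'=\cG'|_E$. If $\ell\subset E$ is a general line, then
$$
\chi(\cG|_E)\ge\chi(G')-\sum_{j\le0}h^0(G'(j)|_\ell)-\sum_{j\ge1}h^1(G'(j)|_\ell).
$$
\end{lemma}

\begin{proof}
Regard all the sheaves $\cG(-jE)$ and $\cG'(-jE)$ as subsheaves of the direct image of the bundle. Define $I_j\subset G'$ by requiring that $I_j(j)$ be the image of $\cG\cap\cG'(-jE)$ in $\cG'(-jE)|_E=G'(j)$, and put $C_j=G'/I_j$. Then $I_j=0$ for $j\ll0$ and $C_j=0$ for $j\gg0$. The image of $\cG(-E)\cap\cG'(-jE)$ in $G'(j)$ is $I_{j-1}(j)$.

For large $k$, filter $\cG/\cG'(-kE)$ and $\cG(-E)/\cG'(-kE)$ by their intersections with the $\cG'(-jE)$, and subtract the two Euler characteristics. This gives
$$
\chi(\cG|_E)=\sum_j\big(\chi(I_j(j))-\chi(I_{j-1}(j))\big).
$$
The equation of a general line $\ell$ is a nonzerodivisor on $G'$ and on the finitely many distinct sheaves $C_j$. Summing by parts, separately for $j\le0$ and for $j\ge1$, we get
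$$
\chi(\cG|_E)=\chi(G')-\sum_{j\le0}\chi(I_{j-1}(j)|_\ell)+\sum_{j\ge1}\chi(C_{j-1}(j)|_\ell).
$$
Since $I_{j-1}|_\ell$ is a subsheaf of $G'|_\ell$, the terms of the first sum are at most $h^0(G'(j)|_\ell)$. Since $C_{j-1}|_\ell$ is a quotient of $G'|_\ell$, the terms of the second are at least $-h^1(G'(j)|_\ell)$.
\end{proof}

\end{document}
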